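\documentclass{article}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}}

\title{Designs of Nearly Linear Size for Path Connected Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $M$-dimensional invariant space of functions on a compact, path-connected homogeneous space admits designs of every size $N\geq CM(\log\log M)^5$, where $C$ is an absolute constant. Kane proved the bound $M(M-1)$ and conjectured $O(M)$.
\end{abstract}

\section{Introduction}

Let $(X,\mu)$ be a probability space and $W$ a finite dimensional space of functions on $X$. A \emph{design} of size $N$ is a list of points $p_1,\ldots,p_N\in X$ so that
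$$
\frac1N\sum_{i=1}^N f(p_i)=\int_X f\,d\mu
$$
for all $f\in W$. Seymour and Zaslavsky showed in \cite{SZ} that designs exist whenever $X$ is path-connected, $\mu$ has full support and the functions are continuous. We ask how large $N$ must be in terms of the number $M$ of independent conditions, when $X$ is homogeneous and its symmetries preserve $W$.

The basic example is that of the spherical designs of \cite{DGS}. For polynomials of degree at most $n$ on $S^d$, Bondarenko, Radchenko and Viazovska proved in \cite{BRV} that $O_d(n^d)$ points suffice. This was extended to algebraic manifolds by Etayo, Marzo and Ortega-Cerd\`a in \cite{EMO}, and to the first $M$ eigenfunctions of a compact Riemannian manifold by Gariboldi and Gigante in \cite{GG}. These bounds are linear in $M$, but their constants depend on the space, and $W$ must consist of all functions up to a given degree or frequency. (See \cite{Dillon} for spheres of growing dimension.) For a general homogeneous problem, the best previous bound that we know of is $M(M-1)$, proved by Kane in \cite{Kane}. He conjectured that $O(M)$ points suffice.

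In this paper, we prove Kane's conjecture up to a power of $\log\log M$. We show that if $X$ is compact, path-connected and homogeneous, then there are designs of every size
$$
N\geq CM(\log\log M)^5 .
$$
The constant is absolute, and nothing is assumed about the group or the frequencies in $W$. We do not prove the conjecture itself.

Our technique is to begin with a random configuration that is a design in expectation, and to fix its random choices from coarse scales to fine ones. Each error that this makes is cancelled exactly by biasing choices that have not yet been fixed. The errors are kept small using recent work in discrepancy theory. This includes the solution of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}, in the form given by Karingula and Lovett \cite{KL}. It also includes an estimate of Akbas and Sra \cite{AS}, which combines that method with matrix bounds of the type proved in \cite{MSS}.

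In Section \ref{BasicSec}, we restate the problem in terms of orbits. In Section \ref{MainSec}, we state our Theorem and reduce it to two Propositions. In Section \ref{RoundSec}, we develop the rounding procedure used for both. In Section \ref{SemiSec}, we handle semisimple groups. In Section \ref{CircleSec}, we handle the center.

\section{Basic Concepts}\label{BasicSec}

We use the terminology of \cite{Kane}.

\begin{defn}
A \emph{topological design problem} $(X,\mu,W)$ consists of a topological space, a Borel probability measure, and a finite dimensional space of bounded continuous real functions. It is \emph{homogeneous} if the homeomorphisms preserving $\mu$ and $W$ act transitively on $X$.
\end{defn}

Let $V$ be the space of functions of mean zero in $W+\langle 1\rangle$, let $M=\dim V$, and let $E:X\to V^*$ be evaluation. Then $p_1,\ldots,p_N$ (which need not be distinct) is a design exactly when $\sum E(p_i)=0$. The following reduction is essentially that of \cite[Section 5]{Kane}. We write $dx$ for normalized Haar measure.

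\begin{lem}\label{OrbitLem}
Suppose that the problem is homogeneous and $X$ is compact and connected. Identify $V^*$ with $V$ using $L^2(\mu)$. Then $E(X)=Gv$ for a compact connected group $G\subset O(V)$ and a vector $v$ with
\begin{equation}\label{IsoEqn}
\int_G xv\,dx=0,\qquad \int_G (xv)(xv)^T dx=1 .
\end{equation}
\end{lem}
\begin{proof}
The support of $E_*\mu$ is a non-empty invariant subset of the compact set $E(X)$, so it is all of $E(X)$. Hence the $L^2$ form on $V$ is definite, and the symmetries act orthogonally. The set $E(X)$ is an orbit of their closure in $O(V)$. Being connected, it is an orbit of the identity component $G$. The invariant measure $E_*\mu$ is the image of $dx$, which gives Equation \ref{IsoEqn}.
\end{proof}

Equation \ref{IsoEqn} passes to invariant subspaces. It implies that $G$ fixes no non-zero vector, and that the projection of $v$ onto an invariant subspace $U$ of $V$ or $V\otimes\mathbb C$ has squared length $\dim U$. We will need the invariant symmetric convex body
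$$
Z=\left\{\int_G h(x)\,xv\,dx : |h|\leq 1\right\}.
$$

\begin{lem}\label{ZLem}
If $y\in kZ$ and $n\geq 2k$, then $xv$ has mean $y/n$ under some probability measure on $G$.
\end{lem}
\begin{proof}
Write $y=k\int h(x)xv\,dx$ and use the density $1+\frac kn(h-\int h)$.
\end{proof}

In the proofs, $M$ will only be an upper bound for $\dim V$, so we may assume that it exceeds any given absolute constant. We put $p=\log\log M$. We write $A\lesssim B$ for $A=O(B)$ with an absolute constant, and $A\asymp B$ if also $B\lesssim A$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Frobenius norm.

\section{The Bound for Homogeneous Spaces}\label{MainSec}

\begin{thm}\label{MainThm}
There is an absolute constant $C$ so that every homogeneous topological design problem with $X$ compact and path-connected and $M\geq3$ has a design of size $N$ for every integer $N\geq CM(\log\log M)^5$.
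\end{thm}

Let $V_0$ be the subspace fixed by the identity component of the center of $G$, and let $V_1=V_0^\perp$. Let $v_0,v_1,Z_0,Z_1$ be the projections of $v$ and $Z$. The image of $G$ in $O(V_0)$ is semisimple. Since the center has finitely many weights on $V_1$, there is a central circle $z:\R/2\pi\mathbb Z\to G$ whose fixed space is exactly $V_0$. The two summands require different arguments.

\begin{prop}\label{SemiProp}
If $y\in kZ_0$ and $N\geq 2k+Cp^4M$ for a large enough absolute constant $C$, then $y$ is a sum of $N$ points of $Gv_0$.
\end{prop}

\begin{prop}\label{CircleProp}
There is a list of $O(p^5M)$ elements $x_j\in G$ with $\sum x_jv_0\in O(M)Z_0$ and with the following property. For every finite extension of the list, there are angles $\theta_j$ so that $\sum z(\theta_j)x_jv_1=0$, the sum being over the extended list.
\end{prop}

These are proved in Sections \ref{SemiSec} and \ref{CircleSec}. Given them, we can prove Theorem \ref{MainThm}.

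\begin{proof}
Take the list from Proposition \ref{CircleProp}. By Proposition \ref{SemiProp}, it extends to a list of exactly $N$ elements with $\sum x_jv_0=0$. Now choose the angles. Since $z$ acts trivially on $V_0$, we have $\sum z(\theta_j)x_jv=0$. By Lemma \ref{OrbitLem}, this is a design.
\end{proof}

\subsection{Examples}

\begin{cor}
Let $M\geq 3$ be the dimension of the space of polynomials of degree at most $n$ on a sphere of positive dimension, a Grassmannian or a unitary group. Then there are designs of strength $n$ and size $O(M(\log\log M)^5)$, uniformly in $n$ and in the space.
\end{cor}

\begin{cor}
If a compact connected Lie group acts linearly on $\R^M$, $M\geq3$, with no non-zero fixed vector, then every orbit contains a non-empty list of $O(M(\log\log M)^5)$ points that sum to $0$.
\end{cor}

\subsection{The Conjecture}

Theorem \ref{MainThm} is optimal apart from the factor $(\log\log M)^5$, since a design of strength $n$ on the circle has $M=2n$ and needs $n+1$ points. Our argument does not remove this factor. Section \ref{SemiSec} uses about $\log\log M$ separate families of at least $M$ points, and Section \ref{CircleSec} uses about $\log\log M$ nested projections.

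\section{Rounding}\label{RoundSec}

In this Section, we show how to fix many random choices at once while keeping several sums close to their expectations. The norm of a measure is its total variation.

\begin{defn}
A norm on a finite dimensional real space \emph{tolerates} a set $U$ if there is a symmetric probability measure $\rho$ on its unit ball with $\|\rho-\rho(\cdot+tu)\|\leq |t|$ for all $u\in U$ and $t\in\R$. A linear map $\Phi$ from a Euclidean space to a normed space has \emph{width} at most $w$ if the norm tolerates $\{\Phi u/w:|u|\leq1\}$.
\end{defn}

A norm that tolerates $U$ also tolerates the convex hull of $\pm U$. The next Lemma and its proof are those of \cite{KL}, written for general measures.

\begin{lem}\label{SignLem}
Let $\rho$ be a probability measure with mean $m$ on a compact set $S\subset\R^d$. If $\|\rho-\rho(\cdot+6u_i)\|\leq 2/3$ for $1\leq i\leq n$, then $m+\sum\pm u_i$ lies in the convex hull of $S$ for some choice of signs.
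\end{lem}
\begin{proof}
We induct on $n$, the case $n=0$ being clear. Let $\rho_\pm$ and $S_\pm$ be the translates by $\pm3u_n$, and put
$$
\rho'=\tfrac12\max(\rho_+,\rho_-)\otimes\delta_0+\tfrac12\min(\rho_+,\rho_-)\otimes\delta_1 .
$$
This is a probability measure on $S'=((S_+\cup S_-)\times\{0\})\cup((S_+\cap S_-)\times\{1\})$, with mean $(m,b)$ for some $b\geq1/3$. Sorting a pair of numbers is an $\ell^1$ contraction, so $\rho'$ satisfies the hypothesis for the vectors $(u_i,0)$. Hence some point $(m+\sum_{i<n}\pm u_i,b)$ is a convex combination of points of $S'$. Each of these can be moved into $S$ by one of $\pm3u_n$, and those with last coordinate $1$ by either. So the convex hull of $S$ contains $m+\sum_{i<n}\pm u_i+tu_n$ for all $t$ in a closed subinterval of $[-3,3]$ of length $6b\geq2$. This interval contains $1$ or $-1$.
\end{proof}

We will use three known results.

First, we use the Fisher information bound of Akbas and Sra \cite[Section 3.1]{AS}, which rests on \cite{AS2}. There are absolute constants $c,C>0$ so that, for real symmetric $A_1,\ldots,A_n$ with $\|\sum A_i^2\|\leq c$, there is an even $C^2$ probability density $\rho$ on $\R^n$ that vanishes unless $\|\sum x_iA_i\|<1$ and satisfies
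\begin{equation}\label{ASEqn}
\int\frac{(\partial_u\rho)^2}{\rho}\leq |u|^2+C\Big\|\sum u_iA_i\Big\|_F^2\qquad\textrm{for all }u\in\R^n.
\end{equation}

Second, we use the Gaussian correlation inequality \cite{Royen}: even log-concave functions of a Gaussian vector are non-negatively correlated.

Third, let $S$ be a standard Gaussian combination of Hermitian $d\times d$ matrices with $\|\sum A_i^2\|\leq1$. Then (see \cite{Buchholz,Tropp})
\begin{equation}\label{KhinEqn}
\E\,\tr\, S^{2k}\leq(2k-1)!!\,d,\qquad \Pr(\|S\|>t)\leq 2de^{-t^2/2}.
\end{equation}

\begin{lem}\label{WidthLem}
\begin{enumerate}
\item[(a)] The identity map from $\ell^2$ to $\ell^\infty$ has width $O(1)$.
\item[(b)] Any $\Phi$ has width $O(\E\|\Phi g\|)$, where $g$ is a standard Gaussian.
\item[(c)] Let $\Phi u=\sum u_iA_i$ for complex rectangular matrices $A_i$. If $\sum A_iA_i^*$ and $\sum A_i^*A_i$ have norm at most $1$, and $\|\Phi u\|_F\leq|u|$, then $\Phi$ has width $O(1)$ in operator norm.
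\item[(d)] Let $\Phi_r$ be finitely many maps to Hilbert spaces with $\|\Phi_r\|_F\leq1$ and $\sum_r|\Phi_ru|^2\leq\Gamma|u|^2$, where $\Gamma\geq2$. Then $(\Phi_r)_r$ has width $O(\sqrt{\log\Gamma})$ in the norm $\max_r|\cdot|$.
\item[(e)] The norm with unit ball $MZ$ tolerates $Gv$.
\end{enumerate}
\end{lem}
\begin{proof}
To prove that the width is $O(w)$, it suffices to find an even density $\rho$ supported on $\{\|\Phi x\|\leq w\}$ with $\int|\partial_u\rho|\lesssim|u|$, and push it forward. By Cauchy--Schwarz, it is enough that $\int(\partial_u\rho)^2/\rho\lesssim|u|^2$.

For (a), use $\prod\cos^2(\pi x_i/2)$ on the cube, as in \cite{GFL}. For (b), take $w=2\E\|\Phi g\|$ and multiply the Gaussian density by $(1-\|\Phi x\|/w)_+$. This factor has mean at least $1/2$ and Lipschitz constant $O(1)$. For (c), apply Equation \ref{ASEqn} to small multiples of the real symmetric dilations of the $A_i$.

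For (d), choose $w\asymp\sqrt{\log\Gamma}$ so that each event $B_r=\{|\Phi_rg|>w/2\}$ has probability at most $1/\Gamma$. Let $\rho$ be proportional to the Gaussian density times $\prod\chi_r$, where
$$
\chi_r(x)=\big(1-(2|\Phi_rx|/w-1)_+^3\big)_+^3 .
$$
These functions are even, log-concave and $C^2$, and $-\chi_r\partial_u^2\log\chi_r\lesssim|\Phi_ru|^2 1_{B_r}$. For $H=\prod_{r'\neq r}\chi_{r'}$, the correlation inequality gives $\E H1_{B_r}\leq\E H/\Gamma$ and $\E H\chi_r\geq\E H/2$. Therefore
$$
\int\frac{(\partial_u\rho)^2}\rho=-\int\rho\,\partial_u^2\log\rho\lesssim|u|^2+\frac1\Gamma\sum_r|\Phi_ru|^2\lesssim|u|^2 .
$$

For (e), use the uniform measure on $MZ$. Its variation in the direction $xv$ is $\int_{\partial(MZ)}|\langle \mathbf n,xv\rangle|/\mathrm{Vol}(MZ)$, where $\mathbf n$ is the unit normal. By invariance this does not depend on $x$. Averaging over $x$ turns the integrand into the support function of $Z$, so the value is $\dim V/M\leq1$.
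\end{proof}

\begin{defn}
Let $\Omega$ be a disjoint union of sets $\Omega_1,\ldots,\Omega_n$. A \emph{weighting} is a finitely supported measure giving each $\Omega_j$ mass $1$. A \emph{selection} is a weighting with one atom in each $\Omega_j$. A \emph{statistic} is a bounded measurable map $f$ from $\Omega$ to a finite dimensional normed space, and we write $f(\nu)=\int f\,d\nu$. The \emph{width of $f$ at $\nu$} is the width of $u\mapsto\sum_\omega u_\omega\sqrt{\nu(\omega)}f(\omega)$.
\end{defn}

\begin{cor}\label{RankOneCor}
Let $f=\bigoplus_I\gamma_I\,a_Ib_I^*$, where the $\gamma_I$ are positive numbers and the $a_I,b_I$ are vector valued functions with $\int a_Ia_I^*d\nu\lesssim1$ and $\int b_Ib_I^*d\nu\lesssim1$. Then the square of the width of $f$ at $\nu$ is at most a constant times
$$
\max_{\omega,I}\gamma_I^2|b_I|^2+\max_\omega\sum_I\gamma_I^2|a_I|^2 .
$$
If $f$ has at most $d\geq2$ rows and columns, it is also at most a constant times $\max_{\omega,I}\gamma_I^2(|a_I|^2+|b_I|^2)\log d$.
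\end{cor}
\begin{proof}
Both matrix variances are $O(\max\gamma_I^2(|a_I|^2+|b_I|^2))$. Also
\begin{equation}\label{FrobEqn}
\Big\|\sum_\omega u_\omega\sqrt{\nu(\omega)}\,a_Ib_I^*\Big\|_F^2\lesssim\sum_\omega u_\omega^2|a_I(\omega)|^2,
\end{equation}
and the same holds with $b_I$ on the right. Now apply Lemma \ref{WidthLem}(c), or Lemma \ref{WidthLem}(b) and Equation \ref{KhinEqn}.
\end{proof}

\begin{prop}\label{RoundProp}
Let $\pi$ be a measure giving each $\Omega_j$ mass $1$. Suppose that we have at most $20$ statistics $f$, with numbers $w_f>0$. Suppose also that, for every weighting $\nu$ with
\begin{equation}\label{RoundEqn}
\|f(\nu-\pi)\|\leq1000\,w_f\quad\textrm{for all }f,
\end{equation}
the norm for each $f$ tolerates the set of vectors $\sqrt{\nu(\omega)}f(\omega)/w_f$. Then some selection satisfies Equation \ref{RoundEqn}.
\end{prop}

The hypothesis on $f$ holds if $f$ has width at most $w_f$ at these $\nu$. It also holds, however large $n$ is, if the norm tolerates the set of values of $f/w_f$.

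\begin{proof}
We round one binary digit at a time, as in \cite{LSV}. By Carath\'eodory's theorem and approximation, there is a weighting $\nu$ with dyadic weights and $\|f(\nu-\pi)\|\leq w_f$ for all $f$. Suppose that the weights are multiples of $2^{-r}$, where $r\geq 1$. Within each $\Omega_j$, pair up the points whose weights are odd multiples. We will move mass $2^{-r}$ one way or the other in each pair $\omega,\omega'$.

Both weights are at least $2^{-r}$, so $2^{-r}(f(\omega)-f(\omega'))$ is $2^{1-r/2}w_f$ times a tolerated vector. Apply Lemma \ref{SignLem} to the product of the measures $\rho$, with these tolerated vectors divided by $180$. We obtain directions for which each $f(\nu)$ changes by at most $360\cdot2^{-r/2}w_f$. The weights are now multiples of $2^{1-r}$. Since $360\sum_{r\geq1}2^{-r/2}<999$, Equation \ref{RoundEqn} persists until we reach a selection.
\end{proof}

\section{Semisimple Groups}\label{SemiSec}

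In this Section, we prove Proposition \ref{SemiProp}. We drop the subscript $0$ and replace $G$ by its semisimple image.

The idea is as follows. The points are arranged in small random clusters. The expected sum of each cluster is an affine function of a parameter, so errors can be cancelled by linear algebra. There are $O(\log M)$ scales, and we cannot afford to use $M$ new points on each. However, fixing a cluster will only make a second order error at low frequencies. The precision at a given frequency therefore improves superlinearly, and that frequency needs new points only $O(\log\log M)$ times.

\subsection{Scales}

Given an invariant inner product on the Lie algebra $\mathfrak g$, with orthonormal basis $X_a$, let $L=-\sum X_a^2$ be the Casimir operator on $V$.

\begin{lem}
The inner product can be chosen so that $1\leq L\leq M^5$.
\end{lem}
\begin{proof}
For the form $-\tr_V(XY)$ we have $\tr\,L=\dim\mathfrak g\leq M^2$. On each irreducible component, some coroot $H$ acts non-trivially. By the representation theory of $\mathfrak{sl}_2$, the eigenvalues of $H$ on $V$ are $i$ times integers of size less than $M$. Hence $|H|^2\leq M^3$. Since $L\geq-H^2/|H|^2$, the scalar by which $L$ acts on this component is at least $M^{-3}$. Now rescale.
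\end{proof}

Let $s=\log_4L$. We treat operators that are scalar on each isotypic component as numbers, and inequalities involving $s$ are to be read on each component. Let $T$ be a power of $2$ between $100\log_2M$ and $200\log_2M$, so that $0\leq s\leq T/40$. Let $K=\lceil100\log_2\log M\rceil$.

Let $\xi$ be a standard Gaussian in $\mathfrak g$, conditioned on $\|\xi L^{-1/2}\|\leq\log M$. This event is invariant under conjugation, and has probability $1-o(1)$ by Equation \ref{KhinEqn}. Let $i\omega$ be a uniformly chosen eigenvalue of $\xi$ on a complex irreducible component. Before conditioning, $\E\omega^2=4^s$. So Equation \ref{KhinEqn} and the Paley--Zygmund inequality give $\E\omega^8\lesssim2^{8s}$ and $\Pr(|\omega|\geq2^{s-1})\geq1/6$.

For real $\sigma$, let $g_\sigma=\exp(u2^{-\sigma}\xi)$ with $u$ uniform on $[-1,1]$. A uniformly chosen eigenvalue $\zeta$ of $g_\sigma$ then satisfies
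\begin{equation}\label{MomentEqn}
\E|\zeta-1|^j\asymp\min(1,2^{s-\sigma})^j\qquad(j=2,4,8).
\end{equation}
By Schur's lemma $\E g_\sigma=\E\zeta$, and for $s\geq\sigma$ the absolute value of this is bounded away from $1$. Hence a product $h_\sigma$ of $O(K)$ independent copies of $g_\sigma$ satisfies
\begin{equation}\label{BlurEqn}
\|h_\sigma-1\|\leq2^{s-\sigma+K/10},\qquad|\E h_\sigma|\leq2^{-10K}\ \textrm{ if }s\geq\sigma .
\end{equation}
Note that $h_\sigma^{-1}$ has the same law as $h_\sigma$.

\subsection{Clusters}

\begin{defn}
A \emph{stage} is a pair $e=(\tau,\ell)$, where $\ell\leq T$ is a power of $2$ and the \emph{time} $\tau\in[0,T]$ is a multiple of $\ell$. Stages are ordered by increasing $\tau$, and then by decreasing $\ell$. The \emph{successor} of $e$ is $(\tau',2\ell)$, where $\tau'$ is the least multiple of $2\ell$ greater than $\tau$, provided that this is a stage. We put $\sigma_e=\tau+2\ell+2K$.
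\end{defn}

There are $O(T)$ stages. At stage $e$ we will create some pairs of elements of $G$. At each iterated successor $e'$ of $e$, each such pair $(x,x')$ is replaced by $(xh,x'h^{-1})$, where $h$ has the law of $h_{\sigma_{e'}}$. The expected final contribution of the pair is thus $(x+x')\phi_ev$, where $\phi_e=\prod_{e'}\E h_{\sigma_{e'}}$. By Equation \ref{BlurEqn},
\begin{equation}\label{PhiEqn}
\phi_e\geq\tfrac12\ \textrm{ if }s\leq\tau+\ell,\qquad|\phi_e|\leq2^{-10K}\ \textrm{ if }s\geq\tau+6\ell+2K .
\end{equation}
If $e$ has no successor, then $\tau+2\ell>T$ and the second range is empty.

The pairs come from clusters of two kinds, each with a parameter $c\in[0,1]$.

A \emph{splitting cluster} has data $(x,g)$, where $x\in G$ and $g$ is a value of $g_\tau$. It produces the pair $(xg,xg^{-1})$ with probability $c$, and otherwise $(x,x)$. We put $Y=g+g^{-1}-2$.

A \emph{sliding cluster} has data $(x,g,\xi')$, where $g$ is a value of $g_{\tau-21\ell}$ and $\xi'$ is a value of $u2^{-\sigma_e}\xi$. For $U$ uniform on $[0,1]$, let
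$$
(u_1,u_2,u_3)=\big(U,\ (c-U)\bmod 1,\ 1_{U\leq c}\big).
$$
The first two entries are uniform, the third is $1$ with probability $c$, and the sum is always $1+c$. (For couplings with constant sum in general, see \cite{WW}.) The cluster places a pair of equal elements at each $x\exp(u_k\xi')$. It then does the same with $xg$ and $1-c$ in place of $x$ and $c$. We put $Y=2(1-g)(\exp\xi'-1)$.

In both cases the expected final contribution is affine in $c$, with derivative $xY\phi_ev$. Each stage has one \emph{team} of clusters of each kind. Define the \emph{profile} $b\geq0$ of a team by $b^2=\phi_e^2\,\E Y^*Y$, where the data are independent with the laws named above. By Equations \ref{MomentEqn} and \ref{PhiEqn},
\begin{align}
\textrm{splitting:}\quad b&\asymp4^{-(\tau-s)_+}|\phi_e|,\label{SplitEqn}\\
\textrm{sliding:}\quad b&\asymp2^{-(\tau-21\ell-s)_+-(\sigma_e-s)_+}|\phi_e|.\label{SlideEqn}
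\end{align}
We also define
$$
r_\tau=2^{-3K-\frac32(\tau-s)_+},\qquad q_e=r_\tau+4^{-(\tau-s)_+}1_{s\leq\tau+6\ell+2K}.
$$
Here $q_e$ will measure the errors made at stage $e$, and errors of size $r_\tau$ will be negligible.

Let $m_e$ be $M/T$ plus the dimension of the part of $V$ on which $|s-\tau|\leq50\ell+10K$. Outside this range,
\begin{equation}\label{WindowEqn}
b+4^{-(\tau-s)_+}|\phi_e|\lesssim2^{-2K}r_\tau
\end{equation}
for both teams. Define $m_e^*$ in the same way, using $|s-\tau|\leq120\ell+12K$. Each team at stage $e$ has $N_e=\lceil p^3m_e^*\rceil$ clusters. For fixed $\ell$, each component is counted in $O(1+K/\ell)$ of the $m_e^*$. Hence the clusters use $O(p^4M)$ points in all.

Finally, there is a \emph{reserve} of $\lceil p^3M\rceil$ single points. These have data $(x_j,\xi_j)$, where $\xi_j$ is a value of $\xi$, and each contributes $x_jv$.

\begin{lem}\label{TeamLem}
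The data can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] Each cluster has $|(b+r_\tau)^{-1}Y\phi_ev|^2\lesssim m_e$.
\item[(b)] For each team, the matrix $J$ with columns $xY\phi_ev$ satisfies $JJ^T+N_er_\tau^2\gtrsim N_e(b+r_\tau)^2$.
\item[(c)] The reserve satisfies $\sum_j(x_j\xi_jv)(x_j\xi_jv)^T\geq1$.
\item[(d)] With all parameters equal to $1/2$, the expected total lies in $O(M)Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider random data, with $x$ Haar distributed, and let $w=(b+r_\tau)^{-1}Y\phi_ev$. By Equation \ref{WindowEqn}, $\E|w|^2=\tr(b^2/(b+r_\tau)^2)\lesssim m_e$.

For $a\in V$, let $Q=\int\langle a,xw\rangle^2dx$. This is the squared $L^2(G)$ norm of a fixed matrix coefficient after $Y$ has acted on it by the right regular representation. Hence $\E Q=|b(b+r_\tau)^{-1}a|^2$.

We claim that $\E Q^2\lesssim(\E Q)^2$. Let $Y'$ be one of the independent factors of $Y$, and let $F$ lie in one isotypic component. Schur's lemma and Equation \ref{MomentEqn} give
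$$
\E|Y'F|^4\leq|F|^2\,\E|Y'^*Y'F|^2\lesssim(\E|Y'F|^2)^2 .
$$
The claim follows by applying this to each factor and summing over components with Minkowski's inequality.

Now condition on $|w|^2\leq Cm_e$ for a large constant $C$. This gives (a), and by Cauchy--Schwarz it changes $\E Q$ by a factor of at most $2$ for every $a$. We treat the reserve in the same way, with $w=L^{-1/2}\xi v$ and $M$ in place of $m_e$.

Apply Proposition \ref{RoundProp} to all of the data, with two statistics. The first is $(xw)(xw)^T$ divided by the size of the team, placed in a separate block for each team and for the reserve. By Corollary \ref{RankOneCor}, its width is $O(p^{-3/2})$ whenever its error is at most $1$. This gives (b) and (c). The second is the expected contribution at parameter $1/2$. It has mean $0$, and its values lie in $12$ times the convex hull of $Gv$. So Lemma \ref{WidthLem}(e) gives (d).
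\end{proof}

The random choices belonging to stage $e$ are those of its own clusters, and the elements $h$ for the older pairs that move at $e$.

\begin{lem}\label{ErrorLem}
Fixing any one choice belonging to stage $e$ changes the expected total by a vector $y$ with $|q_e^{-1}y|^2\lesssim m_e$.
\end{lem}
\begin{proof}
For a splitting cluster this follows from Lemma \ref{TeamLem}(a), since $b+r_\tau\lesssim q_e$. In the other cases $y=Y'\phi_ev$, where $Y'$ is a bounded combination of group elements. By Equation \ref{WindowEqn}, it suffices to show that $\|Y'\|\lesssim4^{s-\tau}$.

For a sliding cluster, $\sum_k\exp(u_k\xi')=3+(1+c)\xi'+O(\|\xi'\|^2)$. The first two terms are not random, and $\|\xi'\|\leq2^{s-\tau}$.

For a pair $(x,x')$ created at time $\tau_0$, we have $\tau-\tau_0\leq2\ell$. Summing Equation \ref{BlurEqn} over its earlier moves gives $\|x-x'\|\leq2^{s-\tau_0+K/5}$. The move changes $x+x'$ by
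$$
(x-x')(h-1)+x'(h+h^{-1}-2).
$$
Since $\tau_0+\sigma_e\geq2\tau+2K$, this has norm at most $4^{s-\tau}$.
\end{proof}

\subsection{Cancelling the Errors}

Introduce $\dim V$ dummy parameters, initially $0$, which add $2^{-T}$ times an orthonormal basis of $V$ to the expected total. A \emph{correction} is a linear map that sends each $y\in V$ to a change of parameters whose effect on the expected total is $y$.

\begin{lem}\label{CorrectLem}
\begin{enumerate}
\item[(a)] For each time $\tau$ there is a correction $R_\tau$, using only dummy parameters and teams at times after $\tau$, with $|R_\tau y|\leq2^{-K/2}M^{-1/2}|r_\tau^{-1}y|$.
\item[(b)] For each team at stage $e=(\tau,\ell)$ there is a correction $R'+R''$, where $R'$ uses only this team and $R''$ uses only the parameters allowed in (a), with
$$
|R'y|+2^{K/4}|R''y|\lesssim N_e^{-1/2}|(b+r_\tau)^{-1}y| .
$$
\end{enumerate}
\end{lem}
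\begin{proof}
We use downward induction on $\tau$. For $\tau=T$, the dummy parameters give (a), since $2^Tr_T\leq2^{-3K}M^{-40}$.

Suppose that (a) holds for $\tau$. By Lemma \ref{TeamLem}(b), we can write $y=Jc+\sqrt{N_e}\,r_\tau y'$, with $c$ and $y'$ linear in $y$ and
$$
|c|+|y'|\lesssim N_e^{-1/2}|(b+r_\tau)^{-1}y|.
$$
Apply $R_\tau$ to the second term. Since $N_e\lesssim p^3M$, this gives (b).

Now let $\tau<T$, and suppose that (b) holds at all later times. We claim that on each component, some team at a later time has $b\gtrsim2^Kr_\tau$. Let $\Delta=\tau-s$. If $\Delta<10$, the splitting team at $(\max(\tau+1,\lfloor s\rfloor),1)$ has $b\gtrsim1$. Otherwise, take a power of two $\ell\in(\Delta/20,\Delta/10]$, and let $\tau'$ be the least multiple of $\ell$ greater than $\tau$. Then $\tau'-21\ell\leq s$, so by Equation \ref{SlideEqn} the sliding team at $(\tau',\ell)$ has
$$
b\gtrsim2^{-\Delta-3\ell-2K}\geq2^{-1.3\Delta-2K}\geq2^Kr_\tau .
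$$
This proves the claim. Split $y$ among these $O(T)$ teams and apply (b) to each part. Each team has at least $M/T$ clusters, so the result has length $O(T^{3/2}2^{-K}M^{-1/2}|r_\tau^{-1}y|)$. This gives (a).
\end{proof}

We can now prove Proposition \ref{SemiProp}.

\begin{proof}
Take the data from Lemma \ref{TeamLem}, with all cluster parameters $1/2$. By Lemmas \ref{ZLem} and \ref{TeamLem}(d), the rest of the $N$ points can be given a law for which the expected total is the target. We fix these points first, and then go through the stages in order. After each step we restore the expected total by a correction that uses only later stages and dummy parameters. We must show that no parameter moves by more than $1/2$ in all.

Consider a stage $e=(\tau,\ell)$. Call the splitting team at $e'=(\tau',\max(1,\ell/2))$ a \emph{helper} of $e$ if $e'$ comes after $e$ and $\tau'\leq\tau+6\ell+2K$. Then $m_{e'}^*\geq m_e$. A stage has $O(K)$ helpers, and a team helps $O(K)$ stages. By Equations \ref{PhiEqn} and \ref{SplitEqn}, on each component either $q_e\lesssim r_\tau$, or $q_e\lesssim b$ for some helper. (At the last stage, the first case always holds.)

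Split $V$ accordingly and apply Lemma \ref{CorrectLem} to the parts. We obtain a correction $R_e'+R_e''$, in which $R_e'$ uses only helpers, so that every $y$ from Lemma \ref{ErrorLem} has
$$
|R_e'y|\lesssim p^{-3/2},\qquad|R_e''y|\lesssim2^{-K/5}.
$$
Apply Proposition \ref{RoundProp} and Lemma \ref{WidthLem}(a) to the statistics $R_e'y$ and $R_e''y$. This fixes all of the choices belonging to $e$, and the total change satisfies the same two bounds in $\ell^\infty$. We cancel it using $R_e'+R_e''$.

The initial points are fixed in the same way. Their only helper is the splitting team at $(0,T)$, which has $b\gtrsim1$ on all of $V$ and at least $p^3\dim V$ clusters.

In total, each parameter moves by $O(Kp^{-3/2}+T2^{-K/5})<1/2$. So the process can be completed. Discarding the dummy parameters leaves $N$ points whose sum is within $2^{-T}\sqrt M<M^{-7}$ of the target.

Finally, replace each reserve point $x_j$ by $x_j\exp(u_j\xi_j)$. The sum changes by $Ju+\Theta(u)$, where $|\Theta(u)|\leq M^6|u|^2$. By Lemma \ref{TeamLem}(c), $J$ has a right inverse $J^+$ of norm at most $1$. For $|y|\leq M^{-7}$, the map $u\mapsto J^+(y-\Theta(u))$ preserves the ball of radius $2M^{-7}$. By Brouwer's theorem it has a fixed point, at which the sum changes by exactly $y$. This removes the remaining error.
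\end{proof}

\section{The Central Circle}\label{CircleSec}

In this Section, we prove Proposition \ref{CircleProp}. The number of scales is no longer bounded in terms of $M$, so the same points must be used at all of them. Two teams will take turns cancelling each other's errors. The main task is to keep the vectors of each team nearly isotropic through infinitely many roundings.

On $V_1\otimes\mathbb C$ write $z(\theta)=e^{i\theta D}$. The set $\Lambda$ of eigenvalues of $D$ consists of non-zero integers. Let $n=\lceil C_1p^5M\rceil$ for a large constant $C_1$, and let $\epsilon=M/n$.

For $t\geq0$, let $\kappa_t$ be the law of a number that is $0$ with probability $1/2$ and otherwise uniform on $[-2^{-t},2^{-t}]$. Its Fourier transform $\psi_t$ takes values in $[1/3,1]$. Put
$$
\phi_t=\prod_{k>t}\psi_k,\qquad\chi_t(\lambda)=\min(1,2^{-t}|\lambda|),\qquad\rho_t(\lambda)=\min\left(\frac{|\lambda|}{2^t},\frac{2^t}{|\lambda|}\right)^{1/4}.
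$$
Conditioning on the first non-zero summand shows that $\kappa=\kappa_{t+1}*\cdots*\kappa_{t'}$ satisfies
\begin{equation}\label{ShiftEqn}
\|\kappa-\kappa(\cdot+h)\|\lesssim2^{t-t'}+(2^t|h|)^{1/2}\qquad(t\leq t'\leq\infty).
\end{equation}
Taking $t'=\infty$ and $h=\pi/\lambda$ gives $\phi_t(\lambda)\lesssim(2^t/|\lambda|)^{1/2}$. Hence $\phi_t\chi_t\lesssim\rho_t^2$. Also $\sum_t\rho_t^2\lesssim1$.

\subsection{Keeping a Team Isotropic}

In this Section, a \emph{team} is a list of $n$ vectors $a_{j,0}=n^{-1/2}x_jv_1$. Its \emph{step} $t$ replaces $a_{j,t}$ by $a_{j,t+1}=z(u_{j,t})a_{j,t}$, where $|u_{j,t}|\leq2^{-t}$. Thus a step is a selection from the sets $\Omega_j=\{j\}\times[-2^{-t},2^{-t}]$. Let $\pi$ be the measure that is $\kappa_t$ on each of these. Put $A_t=\sum_ja_{j,t}a_{j,t}^*$, and suppose that $\|A_0-1\|\leq1/10$.

\begin{prop}\label{FrameProp}
There is an absolute constant $C_2$ so that the following holds if $C_1$ is large enough. We can attach to each step at most six statistics $f$ and numbers $w_f$, depending only on the earlier steps of the team. Call a weighting $\nu$ \emph{acceptable} if $\|f(\nu-\pi)\|\leq3000C_2w_f$ for all $f$. If all steps before $t$ are acceptable, then $1/2\leq A_t\leq2$, and each statistic of step $t$ has width at most $C_2w_f$ at every acceptable weighting.
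\end{prop}

The idea is to divide $A_t$ into blocks, each joining frequencies on opposite sides of some cut. The errors made in such a block at different steps lie in nearly disjoint sets of rows or columns, so we only need to keep them from lining up. Directions in which they begin to line up are set aside, as in the stopping time argument of Cuculescu \cite{Cuc}. After this has been done $O(p)$ times, each vector has so small a component in what remains that an exponential potential suffices.

\begin{proof}
\emph{The blocks.} For an interval $I\subset\Lambda$, the component of each $a_{j,t}$ with frequencies in $I$ has the same squared length $\epsilon_I$, and $\epsilon_\Lambda\leq\epsilon$. Write $I=I_-\cup\{\lambda\}\cup I_+$ in increasing order, where $\epsilon_{I_\pm}\leq\epsilon_I/2$. This defines two \emph{nodes}: the interval $I$ with cut $c=\lambda-1/2$, and the interval $\{\lambda\}\cup I_+$ with cut $c=\lambda+1/2$. Start with $I=\Lambda$, and repeat on the non-empty sets among $I_\pm$. We denote a node by its interval.

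There are at most $2M$ nodes, in $O(\log M)$ generations. Each generation consists of two families of disjoint intervals. Any two distinct frequencies lie on opposite sides of the cut in exactly one node.

Call a node \emph{shallow} if it is in the first $\lceil3\log_2\log M\rceil$ generations, and \emph{deep} otherwise. Define
$$
(\mu_I,\eta_I)=\begin{cases}(\epsilon,\ \sqrt{p\epsilon})&\textrm{if $I$ is shallow,}\\(\epsilon_I,\ \sqrt\epsilon/\log M)&\textrm{if $I$ is deep.}\end{cases}
$$
Let $\delta=\epsilon/\log^3M$. Deep nodes have $\epsilon_I\leq\delta$, and $\sum_I\mu_I\lesssim\epsilon\log^3M$.

Fix a node, and let $D'$ be the restriction of $D-c$ to the frequencies in $I$. Let $a'_{j,0}$ be the corresponding component of $a_{j,0}$. At step $t$, put
$$
a'_j(u)=e^{iuD'}a'_{j,t},\qquad b_j(u)=\frac{\phi_t(D')}{\rho_t(D')}\big(e^{iuD'}-\psi_t(D')\big)a'_{j,t},
$$
and let $a'_{j,t+1}$ and $b_{j,t}$ be their values at $u=u_{j,t}$. Up to a scalar phase, $a'_{j,t}$ is the component of $a_{j,t}$ in $I$. The vector $b_j(u)$ has mean zero under $\kappa_t$, and the multiplier defining it is $O(\rho_t(D'))$. Hence
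$$
|b_j(u)|^2\lesssim\beta_t:=\sum_{\lambda\in I}\epsilon_{\{\lambda\}}\rho_t(\lambda-c)^2,\qquad\sum_t\beta_t\lesssim\epsilon_I .
$$
We record the history of a point in the direct sum
$$
\alpha_{j,t}=\big(\phi_{-1}(D')a'_{j,0},\,b_{j,0},\ldots,b_{j,t-1},0,\ldots\big).
$$
Then $|\alpha_{j,t}|^2\lesssim\epsilon_I$. By telescoping, $\phi_{t-1}(D')a'_{j,t}=U\alpha_{j,t}$, where the row $U=(1,\rho_0(D'),\rho_1(D'),\ldots)$ has norm $O(1)$. Let
$$
E_t=\sum_j\alpha_{j,t}b_{j,t}^* .
$$

\emph{The projections.} Let $q=\lceil7\log_2\log M\rceil$, and let $\theta$ be a large constant times $\eta_I^2$. We keep positive semidefinite matrices $S_1,\ldots,S_q$, initially zero. Before step $t$, let $P_0=1$, and let $P_k$ be the spectral projection of $S_k$ for the eigenvalues above $\theta$. After the step, we add
$$
(P_{k-1}-P_k)E_tE_t^*(P_{k-1}-P_k)
$$
to $S_k$, and we call $R_t=P_qE_t$ the remainder.

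By induction on $t$, the $P_k$ decrease in $k$ and increase in time. Indeed, the term added to $S_k$ vanishes on the range of $P_k$, and its own range lies in that of $P_{k-1}$. For the same reason,
\begin{equation}\label{SEqn}
\|S_k\|\leq\theta+\max_t\|E_t\|^2 .
\end{equation}

Call step $t$ \emph{small} for the node if $\beta_t<\delta$. With sums taken over its earlier small steps, and with $C_3$ a large constant, put
$$
H=\frac1{C_3\delta}\sum R_tR_t^*,\qquad\Psi=M+\tr(e^H-1),\qquad\gamma=\exp\Big(-\sum\beta_t/\delta\Big).
$$
Let $\gamma^+$ be the value of $\gamma$ after the current step.

\emph{The statistics.} At the point $(j,u)$, write $\alpha=\alpha_{j,t}$, $a'=a'_j(u)$ and $b=b_j(u)$. The first two statistics below are taken once over the shallow nodes and once over the deep ones, which makes six in all.
\begin{enumerate}
\item[(1)] The direct sum of the matrices $(\alpha,a',b)(a',b)^*$, with $w_f=\eta_I$.
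\item[(2)] The vectors $(2^{-k}\mu_I\beta_t)^{-1/2}\,b\alpha^*(P_{k-1}-P_k)\alpha_{j',t}$, for all nodes, all $j'$ and $1\leq k\leq q$, normed by the greatest length. Here $w_f^2=p$ for the shallow nodes and $w_f^2=\log M$ for the deep ones.
\item[(3)] The direct sum over all nodes of $(\beta_t+\delta)^{-1/2}P_q\alpha b^*$, with $w_f=1$.
\item[(4)] The direct sum of $\sqrt{\gamma^+}\,e^{H/2}P_q\alpha b^*$ in the Frobenius norm, with $w_f^2=\sum\gamma^+\beta_t\Psi$. Both sums are over the nodes for which the step is small, if there are any.
\end{enumerate}
We prove by induction on $t$ that, for all nodes, all $j$ and $1\leq k\leq q$,
\begin{equation}\label{InductEqn}
\tfrac12\leq A_t\leq2,\qquad\sum_j\alpha_{j,t}\alpha_{j,t}^*\lesssim1,\qquad|P_k\alpha_{j,t}|^2\leq2^{-k}\mu_I .
\end{equation}

\emph{The widths.} Assume Equation \ref{InductEqn} for $t$, and let $\nu$ be acceptable. For fixed $u$, the vectors $(a',b)$ are, up to phases, the images of the $a_{j,t}$ under one bounded operator. Hence $\int(a',b)(a',b)^*d\pi\lesssim1$. For large $C_1$ the error in (1) is at most $1$, so the same bound holds for $\nu$. Thus Corollary \ref{RankOneCor} applies, and the constants in the following estimates do not depend on $C_2$.

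For (1) on the shallow nodes, use the first bound of the Corollary and $\sum\epsilon_I\lesssim p\epsilon$. On the deep nodes, use the second bound. The vectors span a space of dimension at most $M^3$, and $\delta\log M=\eta_I^2$.

For (2), use Lemma \ref{WidthLem}(d). Each coordinate map has Frobenius norm $O(1)$ by Equation \ref{InductEqn}. Summing over $j'$, and using Equations \ref{InductEqn} and \ref{FrobEqn}, we can take $\Gamma\lesssim2^q\sum_I\mu_I^{-1}$. So $\log\Gamma\lesssim p$ for the shallow nodes, and $\log\Gamma\lesssim\log M$ for the deep ones.

For (3), use the first bound of the Corollary and $\sum_I2^{-q}\mu_I/\delta\lesssim1$.

For (4), use Lemma \ref{WidthLem}(b) and
$$
\sum_j|e^{H/2}P_q\alpha_{j,t}|^2\lesssim\sum_j|\alpha_{j,t}|^2+\tr(e^H-1)\lesssim\Psi .
$$
These estimates determine $C_2$. The constants below may depend on it.

\emph{The size of the $E_t$.} Suppose now that the current step is also acceptable, and let sums over $t$ run over all steps so far. Since $b$ has mean zero, (1) gives $\|E_t\|\lesssim\eta_I$. For the updated $P_k$ and $\alpha_j$, (2) gives
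$$
\theta|P_k\alpha_j|^2\leq\alpha_j^*S_k\alpha_j\lesssim w_f^2\,2^{-k}\mu_I\sum_t\beta_t\lesssim\eta_I^2\,2^{-k}\mu_I .
$$
If the constant in $\theta$ is large enough, this proves the third part of Equation \ref{InductEqn}.

By (3), $\|R_t\|^2\lesssim\beta_t+\delta$. So the steps that are not small contribute $O(\epsilon_I)$ to $\|\sum R_tR_t^*\|$. In a small step, $H$ increases by a matrix of norm at most $1$ if $C_3$ is large. By the Golden--Thompson inequality, $\Psi$ then increases by at most $2\|e^{H/2}R_t\|_F^2/(C_3\delta)$. Hence, for large $C_3$, statistic (4) shows that $\sum_I\gamma\Psi$ does not increase. Its initial value is at most $2M^2$, so $\|H\|\lesssim\log M+\epsilon_I/\delta$. Altogether,
$$
\Big\|\sum R_tR_t^*\Big\|\lesssim\delta\log M+\epsilon_I\lesssim\eta_I^2 .
$$
Since $E_t=\sum_k(P_{k-1}-P_k)E_t+R_t$, Equation \ref{SEqn} gives
\begin{equation}\label{EEqn}
\|(E_0,E_1,\ldots)\|\lesssim p\,\eta_I .
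\end{equation}
The matrix $\sum_j\alpha_j\alpha_j^*$ has the $E_t$ above its diagonal, and its diagonal blocks are bounded by an absolute constant. So for large $C_1$ the second part of Equation \ref{InductEqn} holds, with a constant independent of $C_2$ and $t$.

\emph{The size of $A_t-1$.} For a function $m$, let $m\circ A$ be the result of multiplying the $(\lambda,\lambda')$ block of $A$ by $m(\lambda-\lambda')$. If $m$ is the Fourier transform of a measure, then this operation has norm at most that of the measure. Let $B_t=A_{t+1}-\psi_t\circ A_t$. Its blocks with $\lambda=\lambda'$ vanish, and by (1) its compression to a node has norm $O(\eta_I)$. If $t'$ is the current step, then
$$
A_{t'+1}-1=(\psi_0\cdots\psi_{t'})\circ(A_0-1)+\sum_{t\leq t'}(\psi_{t+1}\cdots\psi_{t'})\circ B_t .
$$
The measure with transform $\phi_{t'}$ is supported in $[-2^{-t'},2^{-t'}]$. So by Equation \ref{ShiftEqn}, replacing $\psi_{t+1}\cdots\psi_{t'}$ by $\phi_t$ costs $O(2^{(t-t')/2}\sqrt{p\epsilon})$. It remains to bound $\sum\phi_t\circ B_t$, which we do on the block $\lambda<c<\lambda'$ of each node. Write
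$$
\phi_t(\lambda-\lambda')=\phi_t(\lambda-c)\phi_t(\lambda'-c)+m_t(\lambda,\lambda').
$$

The first term contributes a block of $\sum_t\phi_t(D')B_t\phi_t(D')$. Since $\phi_t(D')a'_{j,t+1}=U\alpha_{j,t}+\rho_t(D')b_{j,t}$, each summand equals
$$
UE_t\rho_t(D')+\rho_t(D')E_t^*U^*+\rho_t(D')\Big(\sum_jb_{j,t}b_{j,t}^*-\int bb^*d\pi\Big)\rho_t(D').
$$
By Equation \ref{EEqn}, statistic (1) and $\sum\rho_t^2\lesssim1$, the sum has norm $O(p\eta_I)$.

For the second term, fix integers $k,k'$ and restrict to
$$
2^{t+k}\leq c-\lambda<2^{t+k+1},\qquad2^{t+k'}\leq\lambda'-c<2^{t+k'+1}.
$$
We bound the norm of multiplication by $m_t$ on this block in two ways. First, $m_t$ is the covariance of $e^{i(\lambda-c)u}$ and $e^{i(\lambda'-c)u}$ under $\kappa=\kappa_{t+1}*\kappa_{t+2}*\cdots$. This gives the bound $O(\min(1,2^k)\min(1,2^{k'}))$.

Second, let $l=\max(k,k')$, and let $F$ be the Fej\'er kernel on $\R$ with spectrum $[-2^{t+l},2^{t+l}]$. On our block, $\phi_t(\lambda-\lambda')$ is the transform of $\kappa-\kappa*F$, which has norm $O(2^{-l/2})$ by Equation \ref{ShiftEqn}. The product $\phi_t(\lambda-c)\phi_t(\lambda'-c)$ satisfies the same bound.

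Together these give $O(2^{-\max(|k|,|k'|)/2})$. For fixed $k,k'$, the blocks for different $t$ have disjoint rows and columns. Summing over $k$ and $k'$, the second term contributes $O(\eta_I)$.

Finally, we sum over the generations and find that
$$
\|A_{t'+1}-1\|\leq\frac1{10}+O\Big(p\cdot p\sqrt{p\epsilon}+\log M\cdot\frac{p\sqrt\epsilon}{\log M}\Big)=\frac1{10}+O(C_1^{-1/2}).
$$
This is at most $1/2$ for large $C_1$, which completes the induction.
\end{proof}

\subsection{Cancelling the Errors}

We can now prove Proposition \ref{CircleProp}.

\begin{proof}
We use two teams, and call all other points \emph{spectators}. All vectors are scaled by $n^{-1/2}$. Team members take steps $0,1,2,\ldots$, and spectators take steps $1,2,\ldots$. Until it is fixed, step $t$ has the law $\kappa_t$. Thus a vector $a$ that has completed step $t$ has expected final value $\phi_t(D)a$. We will keep the expected total equal to $0$.

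A team makes step $t$ in two parts. It first \emph{prepares}, by choosing two candidates $u_j^+,u_j^-$ for each member. This is a selection with respect to $\kappa_t\otimes\kappa_t$, and each candidate receives probability $1/2$. Later it \emph{commits} to one candidate for each member. In between, we may change the probabilities to $(1\pm c_j)/2$. This adds $\phi_t(D)\chi_t(D)\sum_jc_jd_j$ to the expected total, where
$$
d_j=\tfrac12\chi_t(D)^{-1}\big(z(u_j^+)-z(u_j^-)\big)a_{j,t}\in V_1 .
$$

We have $|d_j|^2\lesssim\epsilon$. Since $1-\psi_t^2\asymp\chi_t^2$ and $1/2\leq A_t\leq2$, the expectation of $\sum d_jd_j^T$ lies between positive multiples of $1$. We include $d_jd_j^T$ as a statistic when the team prepares. Its width is $O(\sqrt\epsilon)$ by Corollary \ref{RankOneCor}, so the chosen candidates satisfy $\sum d_jd_j^T\gtrsim1$. Hence any $y\in V_1$ can be cancelled by a vector $c(y)$ that is linear in $y$ and satisfies
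$$
|c(y)|\lesssim|\phi_t(D)^{-1}\chi_t(D)^{-1}y| .
$$

Suppose that one team is prepared for step $t$. Consider any number of choices for other points, concerning their steps $t-1$, $t$ or $t+1$. Since $\phi_{t\pm1}\chi_{t\pm1}\lesssim\phi_t\chi_t$, each of these choices changes the expected total by a vector $y$ with $|c(y)|\lesssim\sqrt\epsilon$.

When we fix these choices by Proposition \ref{RoundProp}, we add seven statistics: the vector $c(y)$ in $\ell^\infty$, and its effect on each statistic $f$ of the prepared team. If $\nu$ is the weighting that gives each candidate probability $1/2$, then $c(y)$ changes $\nu$ by $\sqrt\nu\,u$ for a vector $u$ with $|u|\lesssim\sqrt\epsilon$. So Lemma \ref{WidthLem}(a) and Proposition \ref{FrameProp} give the required tolerance. We conclude that the total change can be cancelled while moving each $c_j$ by $O(\sqrt\epsilon)$, and each $f$ by $O(\sqrt\epsilon\,C_2w_f)$. We say that the prepared team \emph{absorbs} these choices.

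To start the process, use Proposition \ref{RoundProp}, Corollary \ref{RankOneCor} and Lemma \ref{WidthLem}(e) to select two teams from Haar measure, with $\|A_0-1\|\leq1/10$ for each and $\sum x_jv\in O(M)Z$. Let the first team prepare step $0$, with the extra statistic $\frac12(z(u_j^+)+z(u_j^-))x_jv_1$ in the norm with unit ball $MZ_1$. The expected total is now $n^{-1/2}\phi_0(D)y$ for some $y\in O(M)Z_1$.

By Lemma \ref{ZLem}, this is cancelled in expectation by $O(M)$ random spectators. Since $\chi_0=1$ on $\Lambda$, the first team can absorb the choice of their positions. Their expected sum in $V_0$ lies in $O(M)Z_0$, and by adding the statistic $xv_0$ we ensure that their actual sum does too. The two teams and these spectators form our list.

Given any further elements of $G$, make them spectators, each with a uniformly random initial angle. They have expected value $0$ in $V_1$, and the first team absorbs the choice of these angles.

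Now do the following for $t=0,1,2,\ldots$.
\begin{itemize}
\item The second team commits to step $t-1$ (if $t>0$) and prepares step $t$, and the spectators take step $t+1$. The first team absorbs these choices.
\item The first team commits to step $t$ and prepares step $t+1$. The second team absorbs these choices.
\end{itemize}
Whenever a team prepares or commits, we also include its own six statistics, averaged over the two candidates when it prepares. No rounding uses more than $14$ statistics.

We check by induction that every step is acceptable. When a team prepares, each candidate has at least half the weight of its pair, so Proposition \ref{RoundProp} applies with $\sqrt2\,C_2w_f$. The error in $f$ is then at most $1415C_2w_f$. The team next absorbs $O(1)$ roundings. For large $C_1$, these keep $|c_j|\leq1$ and add at most $C_2w_f$ to the error. Committing adds at most $1000C_2w_f$. Hence every weighting that we need to consider is acceptable, and Proposition \ref{FrameProp} allows the process to continue forever.

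The steps of each point sum to an angle $\theta_j$. The expected total is $0$ after every round, and $\phi_t\to1$ on $\Lambda$. In the limit, $\sum z(\theta_j)x_jv_1=0$.
\end{proof}

\end{document}
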